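# The Littlewood problem modulo a prime: the exponent is 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $A\subset\mathbb Z/p\mathbb Z$ with $16\le |A|\le p/2$ satisfies $\|\widehat{1_A}\|_1\gg \log|A|/(\log\log|A|)^2$. Arithmetic progressions show that this is sharp up to the double logarithms. The best previous exponents of $\log|A|$ were $1/2$ for dense sets and $1/4$ in general. We also show that in any finite abelian group, a set with $\|\widehat{1_A}\|_1\le M$ nearly fills a coset of size $|A|\exp(-O(M\log^2M))$.

## 1. Introduction

For a function $f$ on a finite abelian group $G$, write
$$\hat f(\gamma)=\mathbb E_{x\in G}f(x)\overline{\gamma(x)},\qquad \|\hat f\|_1=\sum_{\gamma\in\widehat G}|\hat f(\gamma)|.$$
All implied constants are absolute.

Konyagin [Ko] and McGehee, Pigno and Smith [MPS] proved Littlewood's conjecture that the exponential sum of a set of $n$ integers has $L^1$ norm $\gg\log n$. The analogue modulo a prime is the conjecture that
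$$\|\widehat{1_A}\|_1\gg\log|A|\qquad\text{for all }A\subset\mathbb Z/p\mathbb Z\text{ with }|A|\le p/2. \tag{1}$$
Arithmetic progressions attain this order. Green and Konyagin [GK] raised the problem for dense sets, where it is also called the Littlewood–Gowers problem. The general form appears in [KS2].

The best previous lower bounds I know of are the following; see also [Ga].

| Sets | Lower bound | Source |
|---|---|---|
| density bounded away from $0$ and $1$ | $(\log p/\log\log p)^{1/3}$ | Green–Konyagin [GK] |
| density bounded away from $0$ and $1$ | $(\log p)^{1/2}(\log\log p)^{-3/2}$ | Sanders [Sa1] |
| size $n\le p/2$ | $(\log n)^{1/16-o(1)}$ | Schoen [Sc] |
| size $n\le p/2$ | $(\log n)^{1/4-o(1)}$ | Sanders [Sa3] |

Konyagin and Shkredov [KS1, KS2] proved (1) for $|A|\le\exp((\log p/\log\log p)^{1/3})$. For larger sparse sets they obtained $(\log(p/|A|))^{1/3-o(1)}$. The recent proof of Kahane's conjecture does not cover the modular problem [Oh, §8.3].

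### Results

**Theorem 1.** If $p$ is prime, $A\subset\mathbb Z/p\mathbb Z$ and $16\le|A|\le p/2$, then
$$\|\widehat{1_A}\|_1\gg\frac{\log|A|}{(\log\log|A|)^2}.$$

Thus the least norm of a set of size $n\le p/2$ is $(\log n)^{1+o(1)}$, uniformly in $p$. This settles the exponent. I do not remove the factor $(\log\log|A|)^2$, so (1) in its exact form remains open.

Theorem 1 follows from a statement about all finite abelian groups.

**Theorem 2.** Let $M\ge2$ and $0<\delta\le1/10$. Let $A$ be a nonempty subset of a finite abelian group with $\|\widehat{1_A}\|_1\le M$. Then there is a coset $W$ of a subgroup such that
$$|A\cap W|\ge(1-\delta)|W|,\qquad |W|\ge|A|\exp\big(-O(\delta^{-1}M\log^2(M/\delta))\big).$$

Progressions in $\mathbb Z/p\mathbb Z$ show that a loss of $\exp(-cM)$ is necessary. Sanders's quantitative idempotent theorem [Sa3] has $M^{4+o(1)}$ in the exponent, although it gives a full decomposition of $1_A$ into cosets, which Theorem 2 does not.

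**Theorem 3.** If $p\ge17$ is prime and $f:\mathbb Z/p\mathbb Z\to\mathbb R$, then
$$\min_x|f(x)-\mathbb Ef|\ll\big(\|f\|_\infty\|\hat f\|_1\big)^{1/2}\,\frac{\log\log p}{\sqrt{\log p}}.$$

The main theorem of [GK] has the bound $\|\hat f\|_1(\log\log p/\log p)^{1/3}$. For $A,B\subset\mathbb Z/p\mathbb Z$, the function $f(x)=|A\cap(B+x)|/p$ has $\|f\|_\infty\le\|\hat f\|_1\le1$. So some $x$ satisfies
$$\Big||A\cap(B+x)|-\frac{|A||B|}p\Big|\ll\frac{p\log\log p}{\sqrt{\log p}}.$$
This improves the exponent in Green and Konyagin's answer to a question of Gowers from $1/3$ to $1/2$.

All three theorems rest on the next one. For a probability measure $\mu$ on $G$, put $f_\mu(x)=\mathbb E_{t\sim\mu}f(x+t)$ and $\hat\mu(\gamma)=\mathbb E_{t\sim\mu}\gamma(t)$. We write $nB$ for the $n$-fold sumset of $B$.

**Theorem 4.** Let $M\ge1$ and $0<\varepsilon\le1/2$. There is a positive integer $n=n(M,\varepsilon)\le(2M/\varepsilon)^{O(1)}$ with the following property. Let $G$ be a finite abelian group, let $f:G\to[-1,1]$ have $\|\hat f\|_1\le M$, and let $P\subset G$ be nonempty. Then there are a probability measure $\mu$ on $n(P-P)$ and a set $T\subset G$ such that:

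- (i) $\operatorname{Var}_{t\sim\mu}f(x+t)\le\varepsilon^2$ for every $x\in G$;
- (ii) $|f_\mu(x+s)-f_\mu(x)|\le\varepsilon$ for every $x\in G$ and $s\in T$;
- (iii) $|T|\ge|P|\exp\big(-O(\varepsilon^{-2}M\log^2(2M/\varepsilon))\big)$.

### Method and credits

One step resembles Shkredov's result [Sh] that *every subset of a large spectrum satisfies many additive relations*. A maximal subset with few relations is therefore small, and it generates the spectrum. Because this is a counting inequality, it makes sense relative to any positive-definite measure, with no Bohr set structure. Lemma 5 is the inequality we need. Its strength for functions of small Wiener norm comes from an argument of Méla and Sanders (see [Sa1]). Riesz products relative to a measure also appear in [Sa2].

The strategy of proving continuity and then applying a discrete intermediate value theorem is from [GK]. In earlier arguments, each round of an iteration narrows a Bohr set in all frequencies found so far. With $M$ rounds and $M$ frequencies, this costs about $M^2$ in the exponent.

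We replace the iteration by a single extremal measure, which maximises entropy plus the Fourier mass of $f$ that it captures. Lemma 5 shows that a fluctuation of $f$ on uncaptured frequencies would let us capture more mass at small cost in entropy. Testing an entropic extremiser against its conditionings is an idea I take from [GGMT].

We use Hoeffding's inequality, the Efron–Stein inequality, and two classical bounds for a real polynomial $\Pi$ of degree at most $d$:

- **Bernstein:** $|\Pi'(0)|\le (d/a)\max_{[-a,a]}|\Pi|$.
- **Markov:** $\max_I|\Pi'|\le(2d^2/|I|)\max_I|\Pi|$ for every interval $I$.

The only other outside results are stated in Section 5. They are needed only for sparse sets.

## 2. Large spectra have many relations

Let $\mu$ be a probability measure on $G$ with $\hat\mu\ge0$. For $\Lambda\subset\widehat G$, put
$$R_\Lambda=\prod_{\lambda\in\Lambda}\big(1+\tfrac12\operatorname{Re}\lambda\big),\qquad Z(\Lambda)=\mathbb E_\mu R_\Lambda=\sum_{m\in\{-1,0,1\}^\Lambda}4^{-|m|}\,\hat\mu(\Lambda^m).$$
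Here $|m|=\sum|m_\lambda|$ and $\Lambda^m=\prod\lambda^{m_\lambda}$. When $\mu$ is uniform, $Z(\Lambda)$ is a weighted count of the relations $\Lambda^m=1$.

The quantity $Z(\Lambda)$ increases with $\Lambda$. Since $R_\Lambda\ge0$, every character $\gamma$ satisfies
$$0\le\sum_m4^{-|m|}\hat\mu(\gamma\Lambda^m)=\mathbb E_\mu\,\gamma R_\Lambda\le Z(\Lambda). \tag{2}$$

**Lemma 5.** Let $L$ be a positive integer, and let $h:G\to[-2,2]$ satisfy $\|\hat h\|_1\le2^L$. Then for every $\Lambda\subset\widehat G$,
$$Z(\Lambda)\ge\frac1{12L}\sum_{\lambda\in\Lambda}|\mathbb E_\mu h\lambda|.$$

*Proof.* Choose $\omega_\lambda$ of modulus $1$ with $\omega_\lambda\mathbb E_\mu h\lambda\ge0$. Consider the real polynomial
$$\Psi(z)=\mathbb E_\mu\Big[h\prod_{\lambda\in\Lambda}\big(1+\tfrac z2\operatorname{Re}(\omega_\lambda\lambda)\big)\Big].$$
It has $\Psi'(0)=\frac12\sum_\lambda|\mathbb E_\mu h\lambda|$.

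For $z\in[-1,1]$ the product is nonnegative. Expanding it and using $\hat\mu\ge0$ shows that its mean is at most $Z(\Lambda)$. Hence $|\Psi|\le2Z(\Lambda)$ on $[-1,1]$.

Now expand $h$ in characters as well. By (2), the absolute values of the coefficients of $\Psi$ sum to at most $2^LZ(\Lambda)$. The terms of degree greater than $L$ therefore contribute at most $Z(\Lambda)$ on $[-\frac12,\frac12]$.

So the truncation of $\Psi$ to degree $L$ is bounded by $3Z(\Lambda)$ on that interval. Bernstein's inequality gives $\Psi'(0)\le6LZ(\Lambda)$. ∎

## 3. Proof of Theorem 4

### 3.1. The extremal measure

Put $w(\gamma)=|\hat f(\gamma)|$, and set
$$L=20+\lceil\log_2(M/\varepsilon^2)\rceil,\qquad N=2^L,\qquad K=2\cdot10^6L^2/\varepsilon^2,$$
$$k=N^3,\qquad \ell=1600Lk,\qquad n=8L\ell.$$
Then $k$ and $\ell$ are even, $2K\le k$, $M/N\le2^{-20}\varepsilon^2$, and $n\le(2M/\varepsilon)^{O(1)}$.

Let $\operatorname{Ent}$ denote Shannon entropy, with natural logarithms. Among probability measures $\nu$ on $P$, let $\beta$ maximise the continuous function
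$$J(\nu)=\operatorname{Ent}(\nu)+K\sum_\gamma w(\gamma)\big(|\hat\nu(\gamma)|^k+|\hat\nu(\gamma)|^\ell\big).$$
Every term $|\hat\nu(\gamma)|^k$ or $|\hat\nu(\gamma)|^\ell$ is a convex polynomial in $\nu$. We record three consequences of maximality.

**Entropy.** Comparison with the uniform measure on $P$ gives
$$\operatorname{Ent}(\beta)\ge\log|P|-2KM. \tag{3}$$

**Conditioning.** Let $X\sim\beta$, let $Y$ be a function of $X$, and let $\beta_y$ be the law of $X$ given $Y=y$. We have $\mathbb EJ(\beta_Y)\le J(\beta)$ and $\operatorname{Ent}(\beta)-\mathbb E\operatorname{Ent}(\beta_Y)=\operatorname{Ent}(Y)$. By Jensen's inequality, the $k$th powers do not decrease on average. Hence
$$\sum_\gamma w(\gamma)\big(\mathbb E|\hat\beta_Y(\gamma)|^\ell-|\hat\beta(\gamma)|^\ell\big)\le\frac{\operatorname{Ent}(Y)}K. \tag{4}$$
Every summand is nonnegative, again by Jensen.

**Tilting.** The measure $\beta$ has full support on $P$. Otherwise, moving a small mass $\theta$ to a missing point would increase $J$ by at least $\theta\log(1/\theta)$ minus a term linear in $\theta$. So the derivative of $J$ at $\beta$ vanishes in every direction $\nu-\beta$.

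The first-order Taylor remainder of $\operatorname{Ent}$ at $\beta$ is $-D(\nu\|\beta)$, where $D(\nu\|\beta)=\sum\nu\log(\nu/\beta)$. The corresponding remainder of $|z|^k$ is
$$B(z',z)=|z'|^k-|z|^k-k|z|^{k-2}\operatorname{Re}\big(\bar z(z'-z)\big).$$
The remainders of the $\ell$th powers are nonnegative. Thus $J(\nu)\le J(\beta)$ gives
$$\sum_\gamma w(\gamma)B\big(\hat\nu(\gamma),\hat\beta(\gamma)\big)\le\frac{D(\nu\|\beta)}K \tag{5}$$
for every probability measure $\nu$ on $P$.

Now let $X_1,X_2,\dots$ be independent with law $\beta$, and put
$$S_j=X_1-X_2+\dots+X_{2j-1}-X_{2j},$$
$$f_j(x)=\mathbb Ef(x+S_j)=\sum_\gamma\hat f(\gamma)|\hat\beta(\gamma)|^{2j}\gamma(x),$$
with $f_0=f$. Let $\mu$ be the law of $S=S_n$. It is supported on $n(P-P)$, and $\hat\mu=|\hat\beta|^{2n}\ge0$.

Translating $f$ does not change $w$, so it suffices to prove (i) for $x=0$.

### 3.2. The smoothed functions have small variance

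**Lemma 6.** For every $j\ge k$, $\operatorname{Var}f_j(S)\le16n/(Kk)$.

*Proof.* We first note that, for complex $z,z'$,
$$|z'^k-z^k-kz^{k-1}(z'-z)|\le(k-1)B(z',z). \tag{6}$$
To see this, put $z_t=z+t(z'-z)$. Then
$$\Big|\frac{d^2}{dt^2}z_t^k\Big|=k(k-1)|z_t|^{k-2}|z'-z|^2,\qquad \frac{d^2}{dt^2}|z_t|^k\ge k|z_t|^{k-2}|z'-z|^2.$$
Integrating against $1-t$ on $[0,1]$ gives (6).

Let $u(x)=\mathbb Ef(x+X_1+\dots+X_{k-1})$. Fix $y\in G$, and put $v(t)=u(y+t)-\mathbb Eu(y+X)$. For a probability measure $\nu$ on $P$,
$$\mathbb E_\nu v=\sum_\gamma\hat f(\gamma)\gamma(y)\hat\beta(\gamma)^{k-1}\big(\hat\nu(\gamma)-\hat\beta(\gamma)\big).$$
The sum $\sum_\gamma\hat f(\gamma)\gamma(y)\hat\nu(\gamma)^k$ is an average of values of $f$, so it lies in $[-1,1]$. The same holds with $\beta$ in place of $\nu$. Therefore (5) and (6) give
$$|\mathbb E_\nu v|\le\frac2k+\frac{D(\nu\|\beta)}K.$$

Take $\nu$ proportional to $e^{\pm Kv}\beta$. Then $D(\nu\|\beta)=\pm K\mathbb E_\nu v-\log\mathbb E_\beta e^{\pm Kv}$, so $\log\mathbb E_\beta e^{\pm Kv}\le2K/k$. As $2K/k\le1$,
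$$1+\tfrac12K^2\mathbb E_\beta v^2\le\mathbb E_\beta\cosh(Kv)\le e^{2K/k}\le1+4K/k.$$
Thus $\operatorname{Var}u(y+X)\le8/(Kk)$ for every $y$.

For $j\ge k$, the function $f_j$ is an average of translates of $u$. By convexity of variance, $\operatorname{Var}f_j(y+X)\le8/(Kk)$ for every $y$.

Since $f$ is real, $x\mapsto f(-x)$ has the same weights $w$. Applying the argument to this function gives the same bound for $\operatorname{Var}f_j(y-X)$. The Efron–Stein inequality, applied to the $2n$ independent steps of $S$, finishes the proof. ∎

### 3.3. Fast characters contribute little

Put
$$h=f-\mathbb E_\mu f,\qquad V=\mathbb E_\mu h^2,\qquad b(\gamma)=|\mathbb E_\mu h\gamma|.$$
Then $|h|\le2$, $\|\hat h\|_1\le M+1\le2^L$, and $b\le\sqrt V\le1$.

Call a character $\gamma$ *fast* if $|\hat\beta(\gamma)|^\ell\le1/8$, and *slow* otherwise.

**Lemma 7.** We have
$$\sum_{\gamma\text{ fast}}w(\gamma)b(\gamma)\le\frac MN+\frac{1536L^2}K.$$

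*Proof.* **Step 1: a subset with few relations.** Go through the characters with $b(\gamma)\ge1/N$ in order of decreasing $b$. Start with $\Lambda=\varnothing$, and add $\gamma$ to the current set $\Lambda$ if $\mathbb E_\mu\gamma R_\Lambda\le N^{-2}$.

Each addition increases $Z(\Lambda)$ by $\frac12\mathbb E_\mu\gamma R_\Lambda\le\frac12N^{-2}$. So $Z(\Lambda)\le2$ as long as $|\Lambda|\le N^2$. If $|\Lambda|$ ever reached $N^2$, Lemma 5 would give $N\le24L$, which is false. The final set therefore satisfies
$$|\Lambda|<N^2,\qquad Z(\Lambda)\le2,\qquad\sum_{\lambda\in\Lambda}b(\lambda)\le24L. \tag{7}$$

Fix $\eta\ge1/N$, and let $\Lambda_\eta=\{\lambda\in\Lambda:b(\lambda)\ge\eta\}$. For each $\gamma$ with $b(\gamma)\ge\eta$, there is $\Lambda'\subset\Lambda_\eta$ with
$$\mathbb E_\mu\gamma R_{\Lambda'}>N^{-2}. \tag{8}$$
If $\gamma$ was rejected, take $\Lambda'$ to be the set at that moment. If it was accepted, take $\Lambda'=\{\gamma\}$, for which the left side is at least $1/4$.

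**Step 2: conditioning on this subset captures the spectrum.** Divide the unit circle into $q=200nN^4$ equal arcs. Let $Y$ record which arc contains $\lambda(X)$, for each $\lambda\in\Lambda_\eta$. Since $q\le N^9$,
$$\operatorname{Ent}(Y)\le8L|\Lambda_\eta|. \tag{9}$$
We claim that
$$\mathbb E|\hat\beta_Y(\gamma)|^\ell\ge\tfrac14\qquad\text{whenever }b(\gamma)\ge\eta. \tag{10}$$

Take such a $\gamma$, with $\Lambda'$ as in (8). Define $Y_i$ from $X_i$ as $Y$ is defined from $X$. Put
$$R=R_{\Lambda'}(S),\qquad R^*=\mathbb E[R\mid Y_1,\dots,Y_{2n}].$$
By (7), $\mathbb ER^*\le2$ and $0\le R^*\le2^{N^2}$.

Given all the $Y_i$, any two possible values of $\lambda(S)$ differ by at most $4\pi n/q$, for each $\lambda\in\Lambda'$. Each factor of $R$ is at least $1/2$. So the ratio of any two possible values of $R$ is at most
$$(1+4\pi n/q)^{N^2}\le1+\tfrac14N^{-2}.$$
Hence $|R-R^*|\le\frac14N^{-2}R^*$, and (8) gives $|\mathbb E\gamma(S)R^*|>\frac12N^{-2}$.

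Write $a(y)=|\hat\beta_y(\gamma)|$. The $X_i$ remain independent given the $Y_i$, so
$$\mathbb E\Big[R^*\prod_{i=1}^{2n}a(Y_i)\Big]>\tfrac12N^{-2}. \tag{11}$$

Suppose that (10) fails. Then $a(Y)^\ell<1/2$ with probability at least $1/2$. By Hoeffding's inequality, outside an event of probability at most $e^{-n/4}$, at least $n/2$ indices $i$ have $a(Y_i)^\ell<1/2$. In that case $\prod_ia(Y_i)\le2^{-n/(2\ell)}=N^{-4}$. Since $n\ge N^3$, the left side of (11) is at most
$$2N^{-4}+2^{N^2}e^{-n/4}<\tfrac12N^{-2}.$$
This contradiction proves (10).

**Step 3: maximality.** By (10), each fast $\gamma$ with $b(\gamma)\ge\eta$ contributes at least $w(\gamma)/8$ to the sum in (4). Together with (9), this gives
$$\sum_{\gamma\text{ fast},\ b(\gamma)\ge\eta}w(\gamma)\le\frac{64L}K|\Lambda_\eta|\qquad(\eta\ge1/N).$$
For $\eta<1/N$ the left side is at most $M$. Integrate over $\eta>0$, and use
$$\int_0^\infty|\Lambda_\eta|\,d\eta=\sum_{\lambda\in\Lambda}b(\lambda)\le24L.$$
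This proves the lemma. ∎

### 3.4. Removing the smoothing: proof of (i)

For integers $j\ge0$, put
$$\Gamma(j)=\mathbb E_\mu hf_j=\sum_\gamma c_\gamma|\hat\beta(\gamma)|^{2j},\qquad c_\gamma=\hat f(\gamma)\,\mathbb E_\mu h\gamma.$$
Then $|c_\gamma|=w(\gamma)b(\gamma)$ and $\Gamma(0)=V$. Since $\mathbb E_\mu h=0$, Lemma 6 and Cauchy–Schwarz give
$$|\Gamma(j)|\le4\sqrt{\frac{Vn}{Kk}}\qquad(j\ge k). \tag{12}$$
We extrapolate this bound to $j=0$.

For slow $\gamma$, write $|\hat\beta(\gamma)|^2=e^{-\kappa_\gamma}$, so that $0\le\kappa_\gamma<5/\ell$. Define
$$\Pi(\tau)=\sum_{\gamma\text{ slow}}c_\gamma\sum_{0\le i<20L}\frac{(-\kappa_\gamma\tau)^i}{i!}.$$
This polynomial is real, by the symmetry $\gamma\mapsto\bar\gamma$.

On $I=[0,L\ell]$, the inner sum differs from $e^{-\kappa_\gamma\tau}$ by at most
$$\frac{(5L)^{20L}}{(20L)!}\le(e/4)^{20L}\le\frac1N.$$
By Lemma 7, every integer $j\in I$ therefore satisfies
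$$|\Gamma(j)-\Pi(j)|\le\rho:=\frac{2M}N+\frac{1536L^2}K. \tag{13}$$

Markov's inequality gives
$$\max_I|\Pi'|\le\frac{2(20L)^2}{L\ell}\max_I|\Pi|=\frac1{2k}\max_I|\Pi|.$$
Every point of $I$ is within distance $k$ of an integer $j\in[k,L\ell]$. So $\max_I|\Pi|$ is at most twice the maximum of $|\Pi(j)|$ over these integers. By (12) and (13),
$$V\le3\rho+8\sqrt{\frac{Vn}{Kk}}\le3\rho+\frac V2+\frac{32n}{Kk}.$$
Since $n/k=12800L^2$, we conclude that
$$V\le\frac{12M}N+\frac{10^6L^2}K\le\varepsilon^2.$$
This proves (i).

### 3.5. Almost-periods: proof of (ii) and (iii)

Let $\Delta(s)=\max_x|f_\mu(x+s)-f_\mu(x)|$. We have $\mathbb E|\gamma(X_1-X_2)-1|^2=2(1-|\hat\beta(\gamma)|^2)$. Also $y^{2n}(1-y)\le1/(2n)$ on $[0,1]$. Hence
$$\mathbb E\Delta(X_1-X_2)\le\sum_\gamma w(\gamma)|\hat\beta(\gamma)|^{2n}\sqrt{2(1-|\hat\beta(\gamma)|^2)}\le\frac M{\sqrt n}\le\frac\varepsilon2.$$
So for some $t_0\in P$, the set $E=\{t\in P:\Delta(t-t_0)\le\varepsilon\}$ has $\beta(E)\ge1/2$. Conditioning on membership of $E$ gives
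$$\operatorname{Ent}(\beta)\le\log2+\log|P|-\tfrac12\log(|P|/|E|).$$
By (3), $|E|\ge\frac14e^{-4KM}|P|$. The set $T=E-t_0$ satisfies (ii) and (iii). This proves Theorem 4. ∎

## 4. Proof of Theorem 3

We may assume that $\|f\|_\infty=1$. Put $M=\|\hat f\|_1\ge1$ and
$$\varepsilon=C\sqrt{M/\log p}\,\log\log p,$$
where $C$ is a large constant. If $\varepsilon>1/2$, the result is trivial.

Otherwise $M\le\log p$, and so $\log(2M/\varepsilon)\le2\log\log p$. Apply Theorem 4 with $P=\mathbb Z/p\mathbb Z$. It gives $|T|\ge p^{1-O(1/C^2)}>1$, so $T$ contains some $s\neq0$.

The function $f_\mu-\mathbb Ef$ has mean zero. It changes by at most $\varepsilon$ at each step of the cycle $0,s,2s,\dots$, which covers the group. Hence $|f_\mu(x)-\mathbb Ef|\le\varepsilon$ for some $x$. By (i), $|f(x+t)-f_\mu(x)|\le\varepsilon$ for some $t$. Thus $|f(x+t)-\mathbb Ef|\le2\varepsilon$. ∎

Taking $f=1_A$ already proves Theorem 1 for sets of density bounded away from $0$.

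## 5. Sets of arbitrary size

For a sparse set $A$, the measure in Theorem 4 could be so spread out that $(1_A)_\mu$ is close to $0$ everywhere. We choose $P$ to prevent this, using three published results. In each of them $D\ge2$.

- **Balog–Szemerédi–Gowers** [TV]. If $a_1+a_2=a_3+a_4$ has at least $|A|^3/D$ solutions in $A$, then some $A'\subset A$ satisfies $|A'|\ge D^{-O(1)}|A|$ and $|A'+A'|\le D^{O(1)}|A'|$.
- **Plünnecke–Ruzsa** [TV]. If $|A'+A'|\le D|A'|$, then $|iA'-jA'|\le D^{i+j}|A'|$.
- **Sanders** [Sa2, Theorem 1.1]. If $|A'+A'|\le D|A'|$, then $2A'-2A'$ contains a coset progression
$$Q=x_0+H_0+\Big\{\sum_{i=1}^dl_ix_i:\ l_i\in\mathbb Z,\ 0\le l_i\le L_i\Big\},$$
where $H_0$ is a subgroup, $d=O(\log^62D)$ and $|Q|\ge\exp(-O(\log^72D))|A'|$.

**Lemma 8.** Let $M\ge2$, let $A\subset G$ be nonempty with $\|\widehat{1_A}\|_1\le M$, and let $n$ be a positive integer. There is $P\subset G$ with
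$$|P|\ge|A|\exp\big(-O(M\log M\cdot\log(nM))\big)$$
such that every probability measure $\mu$ on $n(P-P)$ has $\max_x(1_A)_\mu(x)>1/2$.

*Proof.* Write $f=1_A$. Hölder's inequality gives
$$\frac{|A|}{|G|}=\sum_\gamma|\hat f(\gamma)|^2\le M^{2/3}\Big(\sum_\gamma|\hat f(\gamma)|^4\Big)^{1/3}.$$
So $A$ has $|G|^3\sum|\hat f|^4\ge|A|^3/M^2$ additive quadruples. Take $A'$ and $Q$ from the results above, and put
$$U=A'+Q-Q,\qquad U'=U+Q-Q.$$
Then $U'\subset9A'-8A'$, so $|U'|\le M^{O(1)}|A'|$.

Choose characters $\lambda_1,\dots,\lambda_m$ independently, each equal to $\gamma$ with probability $|\hat f(\gamma)|/\|\hat f\|_1$. Set
$$R(x)=\prod_{i=1}^m\Big(1+\frac12\operatorname{Re}\frac{\hat f(\lambda_i)\lambda_i(x)}{|\hat f(\lambda_i)|}\Big).$$
By Fourier inversion, $\mathbb ER(x)=\big(1+f(x)/(2\|\hat f\|_1)\big)^m$. This equals $1$ off $A$ and is at least $(1+1/(2M))^m$ on $A$. So for a suitable $m=O(M\log M)$, we can fix the characters so that
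$$\sum_{x\in A'}R(x)>4\sum_{x\in U'\setminus A}R(x). \tag{14}$$

Fix one representation of each element of $Q$. Divide each interval $[0,L_i]$ into $n$ equal parts, and divide the circle into $13mn$ equal arcs. Partition $Q$ according to the parts containing $l_1,\dots,l_d$ and the arcs containing $\lambda_1(x),\dots,\lambda_m(x)$. Let $P$ be the largest class. Then
$$|P|\ge|Q|\,n^{-d}(13mn)^{-m}.$$
This is the required size, since $\log^72M=O(M)$.

Let $t\in n(P-P)$. Then $\pm t\in Q-Q$, and $|\lambda_i(t)-1|\le1/(2m)$ for all $i$. The second property gives $\frac12\le R(x+t)/R(x)\le2$ for all $x$. Therefore
$$\sum_{x\in U}R(x)f(x+t)\ge\sum_{a\in A'}R(a-t)\ge\frac12\sum_{x\in A'}R(x),$$
$$\sum_{x\in U}R(x)\big(1-f(x+t)\big)\le2\sum_{x\in U'\setminus A}R(x).$$
Subtract, apply (14), and average over $t\sim\mu$. We obtain $\sum_{x\in U}R(x)(2f_\mu(x)-1)>0$. Hence $f_\mu(x)>1/2$ for some $x$. ∎

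**Proof of Theorem 2.** Let $f=1_A$ and $\varepsilon=\sqrt{\delta/2}$. Take $n=n(M,\varepsilon)$ from Theorem 4, then $P$ from Lemma 8, and then $\mu$ and $T$ from Theorem 4. We have
$$|T|\ge|A|\exp\big(-O(\delta^{-1}M\log^2(M/\delta))\big).$$

Since $f^2=f$, conclusion (i) says that $f_\mu(1-f_\mu)\le\delta/2$. So every value of $f_\mu$ lies in $[0,\delta]\cup[1-\delta,1]$.

The set $F=\{x:f_\mu(x)\ge1-\delta\}$ is nonempty by Lemma 8. Since $\varepsilon<1-2\delta$, conclusion (ii) gives $F+s=F$ for all $s\in T$. Thus $F$ contains a coset $x+H$ of the subgroup $H$ generated by $T$, and
$$\mathbb E_{t\sim\mu}\frac{|A\cap(x+t+H)|}{|H|}=\mathbb E_{y\in H}f_\mu(x+y)\ge1-\delta.$$
So some coset $W=x+t+H$ has $|A\cap W|\ge(1-\delta)|W|$, and $|W|\ge|T|$. ∎

**Proof of Theorem 1.** Apply Theorem 2 with $\delta=1/10$ and $M=2\|\widehat{1_A}\|_1\ge2$. Since $|A|\le p/2$, the coset $W$ is not the whole group, so it is a single point. Hence $\log|A|\ll M\log^2M$.

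If $M\ge\log|A|$, we are done. Otherwise $\log M\le\log\log|A|$, and so $M\gg\log|A|/(\log\log|A|)^2$. ∎

## References

[Ga] M. Gabdullin, *Lower bounds for the Wiener norm in $\mathbb Z_p^d$*, arXiv:1908.10723.

[GGMT] W. T. Gowers, B. Green, F. Manners and T. Tao, *On a conjecture of Marton*, Ann. of Math. 201 (2025).

[GK] B. Green and S. Konyagin, *On the Littlewood problem modulo a prime*, Canad. J. Math. 61 (2009), 141–164.

[Ko] S. V. Konyagin, *On a problem of Littlewood*, Math. USSR-Izv. 18 (1982), 205–225.

[KS1] S. V. Konyagin and I. D. Shkredov, *A quantitative version of the Beurling–Helson theorem*, Funct. Anal. Appl. 49 (2015), 110–121.

[KS2] S. V. Konyagin and I. D. Shkredov, *On the Wiener norm of subsets of $\mathbb Z_p$ of medium size*, J. Math. Sci. 218 (2016), 599–608.

[MPS] O. C. McGehee, L. Pigno and B. Smith, *Hardy's inequality and the $L^1$ norm of exponential sums*, Ann. of Math. 113 (1981), 613–618.

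[Oh] P. Ohrysko, *A proof of Kahane's conjecture in the Wiener algebra*, arXiv:2610.14981.

[Sa1] T. Sanders, *The Littlewood–Gowers problem*, J. Anal. Math. 101 (2007), 123–162.

[Sa2] T. Sanders, *On the Bogolyubov–Ruzsa lemma*, Anal. PDE 5 (2012); arXiv:1011.0107.

[Sa3] T. Sanders, *Bounds in Cohen's idempotent theorem*, J. Fourier Anal. Appl. 26 (2020); arXiv:1610.07092.

[Sc] T. Schoen, *On the Littlewood conjecture modulo prime*, Mosc. J. Comb. Number Theory, as cited in [Ga].

[Sh] I. D. Shkredov, *On sets of large exponential sums, I*, arXiv preprint, May 2006.

[TV] T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
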